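# The Laplace spectrum does not determine the lengths of closed geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ we construct Laplace isospectral closed Riemannian manifolds whose sets of lengths of closed geodesics differ. We also show that neither the length of the shortest closed geodesic nor the systole is a spectral invariant: each can differ by an arbitrarily large factor between two isospectral metrics on one manifold. For the shortest closed geodesic, the manifold can be $S^3\times S^3\times S^3\times S^3$. Finally, the Poisson relation for the wave trace can be a strict inclusion in every dimension $n\ge3$.

## 1. Introduction

All Riemannian manifolds in our theorems are smooth, closed and connected. Two are *isospectral* if their Laplacians on functions have the same eigenvalues, with multiplicities.

Let $\operatorname{Len}(M)$ be the set of lengths of nonconstant closed geodesics of $M$, iterates included. Put $\ell(M)=\min\operatorname{Len}(M)$, and let $\operatorname{sys}(M)$ be the least length of a noncontractible loop. The wave trace $W_M(t)=\operatorname{Tr}\cos(t\sqrt\Delta)$ is a distribution determined by the spectrum. The *Poisson relation* of Chazarain [Ch] and Duistermaat–Guillemin [DG] states that

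$$\operatorname{sing\,supp}W_M\cap(0,\infty)\subseteq\operatorname{Len}(M).\tag{1}$$

The following questions are long-standing. They are the two problems stated in the introduction of [Su]; see also [dSGS].

1. Does the Laplace spectrum determine $\operatorname{Len}(M)$?
2. Is (1) always an equality?

### Previous results

Both answers are positive for generic metrics (Colin de Verdière [CdV], Duistermaat–Guillemin [DG]). The lengths can also be recovered for compact locally symmetric spaces of noncompact type [DKV], for flat manifolds [MR], and for generic bi-invariant metrics on compact Lie groups [Su].

Recently Li, Wu and Zhou [LWZ] proved that the spectrum of a 3-manifold gives a positive lower bound for $\ell(M)$. They show that in dimension three the wave trace is singular at $\ell(M)$ if $\ell(M)$ is less than the conjugate radius. They discuss, but do not decide, whether $\ell$ is a spectral invariant.

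The known negative results concern finer data or other operators. Isospectral manifolds can have different multiplicities of lengths (Gordon [Go1]) and different covering spectra (de Smit–Gornet–Sutton [dSGS]). Flat manifolds that are isospectral on $p$-forms for some $p>0$ can have different lengths (Miatello–Rossetti [MR]).

Towards Question 2, Koval and Vig [KV] constructed, for each finite $N$, convex planar domains whose wave trace is $C^N$ near the length of a periodic billiard orbit. To our knowledge, no counterexample to either question was known.

### Results

We answer both questions in the negative.

**Theorem A.** *For every $n\ge4$ there are isospectral locally symmetric $n$-manifolds $M_1,M_2$ with $\operatorname{Len}(M_1)\ne\operatorname{Len}(M_2)$. For $n\ge5$ they can be taken orientable. For $n=4$ both are doubly covered by $S^2\times T^2$, and*

$$\operatorname{Len}(M_2)=\operatorname{Len}(M_1)\sqcup\{\pi\sqrt N:\ N>0,\ N\equiv1 \pmod 4,\ N\text{ not a square}\}.$$

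The sets of primitive lengths then differ as well, since they determine $\operatorname{Len}$. A second construction shows that even the first length is inaudible.

**Theorem B.** *For every $n\ge12$ there is a simply connected $n$-manifold which, for every $K>0$, carries isospectral metrics $g,g'$ with $\ell(g')>K\,\ell(g)$. For $n=12$ one can take $S^3\times S^3\times S^3\times S^3$.*

**Theorem C.** *For every $d\ge2$ and $K>0$, the manifold $S^d\times S^3\times S^3\times T^2$ carries isospectral metrics $g,g'$ with $\operatorname{sys}(g')>K\operatorname{sys}(g)$.*

**Theorem D.** *For every $n\ge3$ there is a locally symmetric $n$-manifold whose wave trace is $C^\infty$ near the length of a closed geodesic.*

We do not settle Question 1 in dimensions 2 and 3, or Question 2 in dimension 2.

### Method

Our starting point is Salvai's computation [Sa] of the sub-Riemannian length spectrum of frame bundles. There a geodesic consists of a curve in the base and a uniform rotation in the fibre. It closes exactly when the base curve closes and the rotation compensates the holonomy. The rotation also fixes the curvature of the base curve, so only special base curves occur.

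Salvai uses this closing condition to prove that certain length spectra agree. We apply it to Riemannian sphere bundles to make them differ. In a sphere, a holonomy can be compensated in several ways, and these can enter the trace with opposite signs.

Sections 2 and 3 treat the case where the holonomy is an involution. Sections 4–7 treat curved connections, with Lemma 2 as the analogue of Salvai's closing condition.

The decomposition by torus weights in Section 4 is familiar from the torus method of Gordon and Schueth [Go2, Sch]. Symmetrizing over a finite group to turn a linear relation into an equality is an idea we take from Larsen and Pink [LP].

## 2. Proof of Theorem A

Let $X=S^2\times(\mathbb R/2\pi\mathbb Z)^2$, where $S^2$ is the unit sphere, and let $\rho$ be the reflection of $S^2$ in the equator. Define

$$\sigma_1(x,y_1,y_2)=(-x,-y_1,-y_2),\qquad \sigma_2(x,y_1,y_2)=(\rho x,\ y_1+\pi,\ y_2).$$

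These are isometric involutions without fixed points. Put $M_i=X/\sigma_i$.

**Spectra.** We have

$$\operatorname{Tr}e^{-t\Delta_{M_i}}=\tfrac12\operatorname{Tr}e^{-t\Delta_X}+\tfrac12\operatorname{Tr}(\sigma_i^*e^{-t\Delta_X}).$$

The spherical harmonics of degree $l$ have eigenvalue $l(l+1)$. On them the antipodal map has trace $(-1)^l(2l+1)$, and $\rho$ has trace $\sum_{|m|\le l}(-1)^{l+m}=1$. On the torus, $y\mapsto-y$ permutes the characters and fixes only the trivial one. Hence, with $q=e^{-t}$,

$$\operatorname{Tr}(\sigma_1^*e^{-t\Delta_X})=\sum_{l\ge0}(-1)^l(2l+1)q^{l(l+1)},$$

$$\operatorname{Tr}(\sigma_2^*e^{-t\Delta_X})=\Big(\sum_{l\ge0}q^{l(l+1)}\Big)\Big(\sum_{m\in\mathbb Z}(-1)^mq^{m^2}\Big)\Big(\sum_{m\in\mathbb Z}q^{m^2}\Big).$$

The equality of these two expressions is Jacobi's identity $\vartheta_1'=\vartheta_2\vartheta_3\vartheta_4$ [WW, §21.41], divided by $2q^{1/4}$. So $M_1$ and $M_2$ have the same heat trace, and therefore the same spectrum.

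**Lengths.** The elements of $\operatorname{Len}(M_i)$ are the speeds of the nonconstant geodesics $\gamma=(x,y):\mathbb R\to X$ that satisfy $\gamma(t+1)=\gamma(t)$ for all $t$, or $\gamma(t+1)=\sigma_i\gamma(t)$ for all $t$.

* The condition $\gamma(t+1)=\gamma(t)$ gives the nonzero numbers $2\pi\sqrt{k_1^2+k_2^2+k_3^2}$, with $k_j\in\mathbb Z$.
* Suppose $\gamma(t+1)=\sigma_1\gamma(t)$. Then $y'=-y'$, so $y$ is constant, and the speed of $x$ is an odd multiple of $\pi$. Every positive odd multiple occurs, with $y=0$.
* Suppose $\gamma(t+1)=\sigma_2\gamma(t)$. Then $y'=(\pi k_1,2\pi k_2)$ with $k_1$ odd. If $x$ has speed $s>0$, then $\rho$ acts on the plane of $x$ as the rotation by $s$. On an invariant plane, $\rho$ is a reflection or the identity, so $s\in2\pi\mathbb Z$. Every such speed, including $0$, occurs on the equator. This gives the numbers $\pi\sqrt{k_1^2+4k_2^2+4k_3^2}$ with $k_1$ odd.

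By Legendre's three-square theorem, every positive $N\equiv1\pmod4$ is a sum of three squares, and exactly one of them must be odd. Thus the last case gives precisely the numbers $\pi\sqrt N$ with $N\equiv1\pmod4$. This proves the theorem for $n=4$. In particular, $\pi\sqrt5$ is a length of $M_2$ but not of $M_1$.

For $n\ge5$, replace $X$ by $X\times(\mathbb R/4\pi\mathbb Z)^{n-4}$. Extend both involutions by a reflection on the first new circle and by the identity on the others. They now preserve orientation. Their traces are multiplied by the same factor, so the quotients remain isospectral. A closed geodesic that moves in a new circle has length at least $4\pi$. Hence the lengths below $4\pi$ are unchanged, and $\pi\sqrt5$ still distinguishes the quotients. ∎

## 3. Proof of Theorem D

For $n\ge4$, Theorem A and (1) show that $W_{M_2}=W_{M_1}$ is smooth near $\pi\sqrt5\in\operatorname{Len}(M_2)$.

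For $n=3$, put

$$\beta=\pi\sqrt{3/2},\qquad Y=S^2\times\mathbb R/2\beta\mathbb Z,\qquad \sigma(x,y)=(\rho x,y+\beta).$$

As in Section 2, the lengths of $Y/\sigma$ are the nonzero numbers

$$\sqrt{j^2\beta^2+4\pi^2k^2}=\pi\sqrt{(3j^2+8k^2)/2},\qquad j,k\in\mathbb Z.$$

The lengths of $Y$ are those with $j$ even. The solutions of $3j^2+8k^2=35$ are $(j,k)=(\pm1,\pm2)$ and $(\pm3,\pm1)$. So $T=\pi\sqrt{35/2}$ is a length of $Y/\sigma$ but not of $Y$, and $W_Y$ is smooth near $T$ by (1).

We have $W_{Y/\sigma}=\frac12(W_Y+W_\sigma)$, where

$$W_\sigma(t)=\operatorname{Tr}\big(\sigma^*\cos t\sqrt{\Delta_Y}\big)=\frac12\sum_{l,m\in\mathbb Z}(-1)^m\cos\Big(t\sqrt{(l+\tfrac12)^2+(\pi m/\beta)^2-\tfrac14}\Big).$$

Let $G(t,z)$, $z\in\mathbb R^2$, be the inverse Fourier transform in $\xi$ of $\cos(t\sqrt{|\xi|^2-1/4})$. It solves

$$(\partial_t^2-\partial_{z_1}^2-\partial_{z_2}^2-\tfrac14)G=0$$

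with initial data $(\delta_0,0)$. For $z\ne0$, the distribution $G(\cdot,z)$ depends only on $|z|$, vanishes for $|t|<|z|$, and is smooth for $|t|\ne|z|$.

Pairing $\cos(t\sqrt{|\xi|^2-1/4})$ with a test function of $t$ gives a Schwartz function of $\xi$. Poisson summation therefore applies and yields

$$W_\sigma(t)=2\pi\beta\sum_{k\in\mathbb Z,\ j\text{ odd}}(-1)^k\,G\big(t,(2\pi k,j\beta)\big).$$

This sum is locally finite in $t$. Only the eight terms with $3j^2+8k^2=35$ can be singular at $T$. They are equal up to sign, with four signs positive and four negative, so they cancel. ∎

## 4. Isospectral sphere bundles

Let $B$ be a closed connected Riemannian manifold with an isometry $w$ such that $w^4=\mathrm{id}$. Let $L\to B$ be any Hermitian line bundle with a unitary connection. For $j\in\mathbb Z/4$, put $L_j=(w^j)^*L$, with the pulled-back connection. Set

$$E_1=L_0\oplus L_2,\qquad E_2=L_1\oplus L_3,\qquad E_3=L_0,\qquad E_4=L_1,$$

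$$M=\{(x,v_1,v_2,v_3,v_4):\ x\in B,\ v_k\in(E_k)_x,\ |v_k|=1\}.$$

The fibre of $M\to B$ is $S^3\times S^3\times S^1\times S^1$. For $a,b>0$, define a metric $g_{a,b}$ on $M$ by giving a curve $\gamma=(x,v_1,\dots,v_4)$ the squared speed

$$|\gamma'|^2=|x'|^2+\sum_{k=1}^4R_k^2\,|\nabla_tv_k|^2,\qquad (R_1,R_2,R_3,R_4)=(a,b,b,a).\tag{2}$$

**Proposition 1.** *The metrics $g_{a,b}$ and $g_{b,a}$ are isospectral.*

*Proof.* **Reduction to the fibre.** Let $\Phi=S^3\times S^3\times S^1\times S^1$, with radii $(a,b,b,a)$. An element $\theta=(\theta_0,\dots,\theta_3)$ of the structure group $(\mathbb R/2\pi\mathbb Z)^4$ rotates the four factors by the angles $(\theta_0,\theta_2)$, $(\theta_1,\theta_3)$, $\theta_0$ and $\theta_1$.

Choose an orthonormal basis of $L^2(\Phi)$ consisting of functions $\phi$ with

$$\Delta\phi=\lambda_\phi\phi,\qquad \phi(\theta\cdot v)=e^{i\nu\cdot\theta}\phi(v),\qquad \nu=\nu_\phi\in\mathbb Z^4.$$

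Take local unitary trivializations in which the connection on $L_j$ is $d+iA_j$. In these the volume measure of $M$ is the product measure. The horizontal derivative of a function $s(x)\phi(v)$ is $(ds-i\sum_j\nu_jA_j\,s)\phi$. Globally, $s$ is a section of $L^{-\nu}=\bigotimes_jL_j^{-\nu_j}$.

Expansion in the basis $\{\phi\}$ thus splits both $L^2(M)$ and its Dirichlet form orthogonally. On the summand of $\phi$, the Laplacian is the operator $\nabla^*\nabla+\lambda_\phi$ on sections of $L^{-\nu}$. Therefore

$$\operatorname{Tr}e^{-t\Delta_M}=\sum_{\nu\in\mathbb Z^4}Z_\nu(t)\,m_\nu(t),\qquad m_\nu(t)=\sum_{\nu_\phi=\nu}e^{-t\lambda_\phi}.\tag{3}$$

Here $Z_\nu$ is the heat trace of $\nabla^*\nabla$ on $L^{-\nu}$, which does not depend on $a,b$. All terms are nonnegative.

Since $w$ is an isometry and $w^*L_j=L_{j+1}$, the function $Z_\nu$ is invariant under cyclic permutation of the entries of $\nu$. So (3) depends only on the cyclic averages of the $m_\nu$. These are the Fourier coefficients of the cyclic average of

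$$\chi_{a,b}(\theta)=\sum_\nu m_\nu(t)e^{i\nu\cdot\theta}.$$

It suffices to show that this average is symmetric in $a$ and $b$.

**The trace on the fibre.** A circle of radius $R$, rotated by $\alpha$, contributes to $\chi_{a,b}$ the factor

$$\Theta_R(\alpha)=\sum_{n\in\mathbb Z}e^{-tn^2/R^2}e^{in\alpha}.$$

On the 3-sphere of radius $R$, the harmonic polynomials of degree $n-1$ have eigenvalue $(n^2-1)/R^2$. The trace on them of the rotation by $(\alpha,\alpha')$ is the coefficient of $z^{n-1}$ in

$$\frac{1-z^2}{(1-2z\cos\alpha+z^2)(1-2z\cos\alpha'+z^2)}=\sum_{n\ge1}\frac{\cos n\alpha-\cos n\alpha'}{\cos\alpha-\cos\alpha'}\,z^{n-1}.$$

This expansion follows by subtracting two copies of the identity $(1-z^2)/(1-2z\cos\alpha+z^2)=1+2\sum_{n\ge1}z^n\cos n\alpha$. Hence the 3-sphere contributes the factor

$$e^{t/R^2}\,\frac{\Theta_R(\alpha)-\Theta_R(\alpha')}{2(\cos\alpha-\cos\alpha')}.$$

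Put

$$P_j=\Theta_a(\theta_j)\Theta_a(\theta_{j+1}),\qquad Q_j=\Theta_b(\theta_j)\Theta_b(\theta_{j+1}),$$

$$D=(\cos\theta_0-\cos\theta_2)(\cos\theta_1-\cos\theta_3).$$

Multiplying the four factors gives, on the dense set where $D\neq0$,

$$\chi_{a,b}=\frac{e^{t/a^2+t/b^2}}{4D}\,(P_0-P_1)(Q_0-Q_{-1}).$$

The substitution $\theta_j\mapsto\theta_{j+1}$ sends $D$ to $-D$. The cyclic sum of $\chi_{a,b}$ is therefore $e^{t/a^2+t/b^2}/(4D)$ times

$$\sum_{j\in\mathbb Z/4}(-1)^j(P_j-P_{j+1})(Q_j-Q_{j-1})=\sum_{j\in\mathbb Z/4}(-1)^j\,(P_jQ_j-P_jQ_{j+2}).$$

In this equality, the terms $P_jQ_{j-1}$ and $P_{j+1}Q_j$ cancel after a shift of index. The right side is symmetric in $P$ and $Q$, as one sees by replacing $j$ with $j+2$ in its second term. So it is symmetric in $a$ and $b$. ∎

## 5. The closing condition

Let $F_k$ be the curvature of $E_k$. A variation of $\gamma$ has a base component $\xi$ and vertical components $\zeta_k\perp v_k$, which can be chosen independently. It changes $\nabla_tv_k$ at the rate $\nabla_t\zeta_k+F_k(\xi,x')v_k$. The first variation of the energy of (2) thus gives the geodesic equations

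$$\nabla_t^2v_k=-|\nabla_tv_k|^2v_k,\qquad \langle\nabla_tx',\xi\rangle=\sum_kR_k^2\,\langle F_k(\xi,x')v_k,\nabla_tv_k\rangle\quad\text{for all }\xi.\tag{4}$$

All inner products here are real. Along a geodesic, $\omega_k=|\nabla_tv_k|$ and $|x'|$ are constant.

**Lemma 2.** *Let $x:\mathbb R/\mathbb Z\to B$ be a smooth loop in an open set over which each $L_j$ has a unitary trivialization, with connection $d+iA_j$. Put $\theta_j=\int_xA_j$, and assume $|\theta_j|<\pi$ for all $j$. The following are equivalent.*

*(i) $x$ is the projection of a geodesic $\gamma:\mathbb R/\mathbb Z\to(M,g_{a,b})$ with all $\omega_k<\pi$.*

*(ii) There are $p_0,\dots,p_3\ge0$, with $p_0+p_2=p_1+p_3=1$ and with $p_jp_{j+2}=0$ whenever $|\theta_j|\ne|\theta_{j+2}|$, such that*

$$\langle\nabla_tx',\cdot\rangle=\sum_j\mu_j\,\theta_j\,dA_j(\cdot,x'),\tag{5}$$

*where*

$$(\mu_0,\mu_1,\mu_2,\mu_3)=(a^2p_0+b^2,\ \ b^2p_1+a^2,\ \ a^2p_2,\ \ b^2p_3).$$

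*For corresponding $\gamma$ and $(p_j)$, we have $|\gamma'|^2=|x'|^2+\sum_j\mu_j\theta_j^2$.*

*Proof.* Assume (i). Write the $L_j$-component of $v_k$ as $\exp\big(-i\int_0^tA_j(x')\big)\,u(t)$. The first equation in (4) and the periodicity of $v_k$ become

$$u''=-\omega_k^2u,\qquad u(t+1)=e^{i\theta_j}u(t).$$

So $u$ is a combination of $e^{\pm i\omega_kt}$, and is constant if $\omega_k=0$. Each frequency that occurs is congruent to $\theta_j$ modulo $2\pi$. It then equals $\theta_j$, because both lie in $(-\pi,\pi)$. Thus $u(t)=e^{i\theta_jt}u(0)$, and $|\theta_j|=\omega_k$ unless $u=0$.

Let $p_0,p_2$ be the squared norms of the two components of $v_1$, and let $p_1,p_3$ be those of $v_2$. They satisfy the conditions in (ii). The curvature of $L_j$ is $i\,dA_j$. Hence the component above contributes $R_k^2|u|^2\theta_j\,dA_j(\xi,x')$ to the second equation in (4), and $R_k^2|u|^2\theta_j^2$ to (2). Summing over the components gives (5) and the formula for $|\gamma'|^2$.

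Conversely, assume (ii). Take $u=\sqrt{p_j}\,e^{i\theta_jt}$ for the components of $v_1,v_2$, and $u=e^{i\theta_jt}$ for $v_3,v_4$. The resulting curve is periodic, solves (4), and has all $\omega_k<\pi$. ∎

## 6. Proof of Theorem B

We construct a base in which only four circles can carry short closed geodesics of $M$. We then choose the connection so that (5) is solvable on one of them for $g_{a,b}$, and on none of them for $g_{b,a}$.

### 6.1. A local model

Let $d\ge4$, and use polar coordinates $(r,u)$ on $\mathbb R^d$, with $u\in S^{d-1}$. Choose $\psi\in C_c^\infty((\frac12,\frac32))$ with $\psi(1)=0$ and $\psi'\le1$, where $\psi'(r)=1$ exactly at $r=1$. Put

$$f(r,u)=r-(u_1^2+u_2^2)\,\psi(r),\qquad g_*=dr^2+f^2g_{S^{d-1}}.$$

Then $\partial_rf\ge0$, with equality exactly on the circle

$$c=\{r=1,\ u_1^2+u_2^2=1\}.$$

In particular $f>0$ for $r>0$. So $g_*$ is a smooth metric on $\mathbb R^d$, Euclidean outside $\{\frac12<r<\frac32\}$. Moreover,

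$$\operatorname{Hess}r=f\,\partial_rf\;g_{S^{d-1}}\ge0.\tag{6}$$

The sphere $\{r=1\}$ carries the unit round metric, and by (6) its second fundamental form vanishes at the points of $c$. Hence $c$ is a closed geodesic of length $2\pi$.

*Every nonconstant geodesic $\mathbb R\to(\mathbb R^d,g_*)$ with bounded image runs along $c$.* Indeed, $r^2$ is smooth, convex and bounded along such a geodesic, so it is a positive constant. Then (6) forces $\partial_rf=0$ along the geodesic.

Let $U=\{\frac12<r<\frac32,\ u_1^2+u_2^2>\frac12\}$, an open neighbourhood of $c$, and let $\varphi=\arg(u_1+iu_2)$. For $m\in\mathbb Z/4$, choose a smooth 1-form $\alpha_m$ on $\mathbb R^d$, supported in $\{r<2\}$, such that

$$\alpha_m=\Big(q_m+\frac{z_m}{q_m}\,u_3\Big)d\varphi\quad\text{on }U.$$

The constants are

$$(q_0,q_1,q_2,q_3)=(1,2,3,4),\qquad (z_0,z_1,z_2,z_3)=(0,1,-5,7).$$

The sums $y_m=z_m+z_{m+1}$ are

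$$(y_0,y_1,y_2,y_3)=(1,-4,2,7).\tag{7}$$

### 6.2. Inserting the model

Let $B$ be any closed connected $d$-manifold with a diffeomorphism $w$ that satisfies $w^4=\mathrm{id}$ and has an orbit of four points. Let $L\to B$ be any Hermitian line bundle. These data determine the smooth manifold $M$ of Section 4.

Choose an embedding $\kappa$ of the closed unit ball in $B$ whose four translates under $w$ are disjoint. Choose a $w$-invariant metric $h$ for which $\kappa^*h$ is Euclidean. Choose a unitary connection $\nabla^0$ on $L$ that equals $d$ in a unitary trivialization over each translate.

For small $\varepsilon>0$, the four charts

$$\kappa_m(p)=w^m\kappa(\varepsilon p),\qquad |p|<1/\varepsilon,$$

are Euclidean for the metric $\varepsilon^{-2}h$. In chart $m$, replace this metric by $g_*$ and replace $\nabla^0$ by $d+i\varepsilon\alpha_m$. Both changes take place in $\{r<2\}$. The map $w$ is an isometry of the new metric, and in chart $m$ the connection form of $L_j$ is

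$$A_j=\varepsilon\,\alpha_{m+j}.$$

**Proposition 3.** *Fix $\Lambda>7$. For all sufficiently small $\varepsilon$,*

$$\ell(g_{\Lambda,2\Lambda})<7\qquad\text{and}\qquad \ell(g_{2\Lambda,\Lambda})>\Lambda.$$

*Proof.* Constants $C$ may depend on $\Lambda$ and the fixed data, but not on $\varepsilon$ or on the geodesic considered.

**Step 1: the closing condition over $c$.** Suppose that $x$ traverses the circle $c$ in chart $m$ at constant speed, $n$ times, where $0<|n|\le\Lambda$. Then $\nabla_tx'=0$, and

$$\theta_j=2\pi n\varepsilon\,q_{m+j},\qquad \theta_j\,dA_j=2\pi n\varepsilon^2z_{m+j}\,du_3\wedge d\varphi.$$

For small $\varepsilon$ the numbers $|\theta_j|$ are less than $\pi$. They are distinct, so in Lemma 2 every $p_j$ is $0$ or $1$. Since $(du_3\wedge d\varphi)(\cdot,x')\ne0$, equation (5) says that $\sum_j\mu_jz_{m+j}=0$. Equivalently,

$$a^2(p_0y_m+p_2y_{m+1})+b^2(p_1y_m+p_3y_{m-1})=0.\tag{8}$$

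For $(a,b)=(\Lambda,2\Lambda)$, take $m=0$, $n=1$ and $p_1=p_2=1$. Then (8) holds, because $y_1+4y_0=0$. Lemma 2 gives a closed geodesic of squared length $4\pi^2+O(\varepsilon^2)$. This proves the first inequality.

For $(a,b)=(2\Lambda,\Lambda)$, equation (8) requires $4y_j+y_k=0$ with $j\in\{m,m+1\}$ and $k\in\{m,m-1\}$. In particular $j-k\in\{0,1,2\}$ modulo $4$. By (7), the only solution of $4y_j+y_k=0$ is $(j,k)=(0,1)$, and for it $j-k\equiv3$. So (8) has no solution.

Now suppose that $\gamma:\mathbb R/\mathbb Z\to M$ is a nonconstant geodesic of $g_{2\Lambda,\Lambda}$ of length at most $\Lambda$. All radii are at least $\Lambda$, so $\omega_k\le1<\pi$. Let $x$ be the projection of $\gamma$, and let $l=|x'|\le\Lambda$ be its length. We will show that, for small $\varepsilon$, the loop $x$ is nonconstant and runs along one of the four copies of $c$. This contradicts Step 1.

**Step 2: $x$ has small geodesic curvature.** There are two cases.

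* (I) The loop meets $\{r\le2\}$ in some chart $m$. It then stays in the region $\{r\le\Lambda+2\}$ of that chart, where $A_j=\varepsilon\alpha_{m+j}$.
* (II) The loop avoids these four balls. Near it the metric is $\varepsilon^{-2}h$ and the connection is $\nabla^0$, and its $h$-length is at most $\varepsilon\Lambda$. Fix in advance a finite cover of $B$ by relatively compact coordinate balls, with trivializations of the $L_j$ in which the unmodified connection forms are $C^1$-bounded. For small $\varepsilon$, the loop lies in one of these balls.

In both cases $|A_j|\le C\varepsilon$ and $|dA_j|\le C\varepsilon$ along $x$, in the new metric of $B$. Hence $|\theta_j|\le C\varepsilon l<\pi$, and Lemma 2 applies.

If $l=0$, the lemma gives $|\gamma'|=0$, which is excluded. So $l>0$. Equation (5) gives $|\nabla_tx'|\le C\varepsilon^2l^2$. Thus the geodesic curvature of $x$ is at most $C\varepsilon^2$.

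**Step 3: case (II) is impossible.** With respect to $h$, the loop would have geodesic curvature at most $C\varepsilon$ and length at most $\varepsilon\Lambda$. Parametrize it by $h$-arclength in its coordinate ball. Its coordinate velocity is bounded below in norm and has mean zero, while its coordinate acceleration is bounded above. This forces a lower bound on its $h$-length that is independent of $\varepsilon$, a contradiction for small $\varepsilon$.

**Step 4: in case (I), $x$ lies in $U$ for small $\varepsilon$.** Otherwise there is a sequence of such loops, with $\varepsilon\to0$, each containing a point outside $U$. Parametrize each periodically on $\mathbb R$ by arclength, starting at that point.

These curves lie in the compact set $\{r\le\Lambda+2\}$ of $(\mathbb R^d,g_*)$, and their geodesic curvatures tend to zero uniformly. By Arzelà–Ascoli, a subsequence converges in $C^1_{\mathrm{loc}}$ to a unit speed geodesic. The limit has bounded image and starts outside $U$. This contradicts §6.1.

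**Step 5: $x$ runs along $c$.** On $U$ we have $dA_j(\partial_r,\cdot)=0$. So (5) gives $\langle\nabla_tx',\nabla r\rangle=0$, and by (6)

$$(r\circ x)''=\operatorname{Hess}r\,(x',x')\ge0.$$

A periodic convex function is constant. Hence $x'$ is a nonzero vector tangent to a level set of $r$, and $\operatorname{Hess}r\,(x',x')=0$. By (6), $\partial_rf=0$ along $x$, so $x$ lies in $c$. It has constant nonzero speed, so it is one of the loops excluded in Step 1. ∎

By Proposition 1, the two metrics in Proposition 3 are isospectral. Taking $\Lambda>7\max(K,1)$ gives the inequality in Theorem B. It remains to choose the topology.

### 6.3. The underlying manifold

The dimension of $M$ is $d+8$.

For $d=4$, take $B=S^2\times S^2$ and $w(x,y)=(y,\tau x)$, where $\tau$ is a half-turn of $S^2$. Let $L$ be the Hopf line bundle pulled back from the first factor. Then $L_1$ is the Hopf bundle pulled back from the second factor. The space of triples $(x,v_3,v_4)$ is therefore $S^3\times S^3$. All complex line bundles over $S^3\times S^3$ are trivial, so $E_1$ and $E_2$ become trivial over it. Hence $M\cong(S^3)^4$.

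For $d\ge5$, start with a rotation of $S^d$ of order four. Form the equivariant connected sum with four copies of $S^2\times S^{d-2}$ along an orbit of four points. This gives a simply connected manifold $B$ with a diffeomorphism $w$ of order four. The group $\pi_2(B)=H_2(B)$ has a basis $e,\,w_*e,\,w_*^2e,\,w_*^3e$.

Choose $L$ so that $c_1(L)$ takes the values $1,0,0,0$ on this basis. The boundary map

$$\pi_2(B)\to\pi_1(S^3\times S^3\times S^1\times S^1)=\mathbb Z^2$$

is, up to sign, $(c_1(L_0),c_1(L_1))$. This pair takes the value $(1,0)$ on $e$ and $(0,1)$ on $w_*^3e$. So the boundary map is onto, and the homotopy exact sequence gives $\pi_1(M)=0$. This completes the proof of Theorem B. ∎

## 7. Proof of Theorem C

Let $B=S^d$, let $w$ be a rotation of order four, and let $L$ be trivial. Then $M=S^d\times S^3\times S^3\times T^2$. A loop in $M$ is contractible exactly when the winding numbers $n_0$ of $v_3$ and $n_1$ of $v_4$ both vanish.

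**The construction.** Fix $\Lambda>1$, and put

$$\delta=1/\Lambda,\qquad (\eta_0,\eta_1,\eta_2,\eta_3)=(2\pi+\delta,\ 0,\ 0,\ \delta).$$

Choose a closed tube $V\cong(\mathbb R/\mathbb Z)\times\{s\in\mathbb R^{d-1}:|s|\le1\}$ in $B$ whose translates $V_m=w^mV$ are disjoint. Transport its coordinates $(\varphi,s)$ to each $V_m$.

Choose a $w$-invariant metric $h$ equal to $d\varphi^2+|ds|^2$ on each $V_m$. Choose a 1-form $A$ on $B$ equal to $\eta_m\,d\varphi$ on $V_m$, and give $L$ the connection $d+iA$. Then $A_j=(w^j)^*A$ equals $\eta_{m+j}\,d\varphi$ on $V_m$.

Take $N>\Lambda\max(3,\sup|A|_h)$. Choose a smooth function $F(s)\ge1$ with $F(0)=1$ and $F=N$ for $|s|\ge\frac13$. Give $B$ the $w$-invariant metric that equals $N^2h$ outside the tubes and equals

$$F(s)^2d\varphi^2+N^2|ds|^2$$

on each tube. By Proposition 1, the metrics $g=g_{\Lambda^2,\Lambda}$ and $g'=g_{\Lambda,\Lambda^2}$ are isospectral.

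**We have $\operatorname{sys}(g)\le\sqrt2$.** Let $x(t)=(t,0)\in V_0$. Along this loop $A_1=A_2=0$. Take $v_1\in L_2$, $v_2\in L_1$ and $v_4\in L_1$ constant, so that they are parallel. Take $v_3=e^{-2\pi it}$, so that $|\nabla_tv_3|=\delta$. This loop has $n_0=-1$. Since $R_3=\Lambda$ for $g$, its length is $\sqrt{1+\Lambda^2\delta^2}=\sqrt2$.

**We have $\operatorname{sys}(g')\ge\Lambda$.** Let $\gamma$ be a loop of $g'$-length less than $\Lambda$. Let $x$ be its projection, and put $\theta_j=\int_xA_j$. Then

$$\int|\nabla_tv_3|\,dt\ge|2\pi n_0+\theta_0|,\qquad \int|\nabla_tv_4|\,dt\ge|2\pi n_1+\theta_1|.$$

For $g'$ we have $R_3=\Lambda^2$ and $R_4=\Lambda$. Hence

$$|2\pi n_0+\theta_0|<\delta,\qquad |2\pi n_1+\theta_1|<1.\tag{9}$$

It suffices to show that $|\theta_0|,|\theta_1|\le1$, since then (9) gives $n_0=n_1=0$.

If $x$ avoids the four sets $\{|s|\le\frac13\}$, its $h$-length is less than $\Lambda/N$, and so $|\theta_j|<1$ for all $j$.

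Otherwise $x$ stays in one tube $V_m$, because leaving the tube would take length at least $2N/3>\Lambda$. It winds $n$ times around the tube, with $|n|<\Lambda$, and

$$(\theta_0,\theta_1)=n(\eta_m,\eta_{m+1}).$$

If $n=0$ or $m\in\{1,2\}$, both numbers have absolute value less than $1$. If $n\ne0$ and $m\in\{0,3\}$, then $\theta_0\equiv n\delta\pmod{2\pi}$ with $\delta\le|n\delta|<1$. This contradicts the first inequality in (9).

So $\gamma$ is contractible. Taking $\Lambda>\sqrt2\,K$ completes the proof. ∎
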